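\documentclass[11pt]{amsart}
\usepackage{a4wide,enumerate,amsmath,amssymb,hyperref}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathbb H}
\newcommand{\JJ}{\mathbb J}
\newcommand{\cc}{\mathbf c}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\bE}{\mathbf E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\sA}{\mathsf A}
\newcommand{\sV}{\mathsf V}
\newcommand{\pp}{\mathsf p}
\newcommand{\del}{\partial}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
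\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title[Singularities in one dimension]{Finite-time singularities for the Maxwell--Stefan system in one space dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that smooth solutions of the ideal Maxwell--Stefan system with constant, symmetric and positive diffusivities can become discontinuous in finite time in one space dimension, and hence in every dimension. The concentrations stay away from zero, the fluxes grow like $(T-t)^{-1/2}$, and the singularity is discretely self-similar. The construction uses a large but finite number of species. Dilute species modulate the friction between abundant ones, and their own fine structure is rebuilt at every scale. In particular, the bound on the fluxes under which weak solutions are known to be unique does not follow from smoothness and positivity of the data.
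\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Maxwell--Stefan equations are the standard model for diffusion in a mixture of gases. Strong solutions exist for a short time \cite{Bo11,HMPW17}, and weak solutions exist for all times \cite{JuSt13}. A weak solution is unique as long as a strong one exists \cite{HuJuTz22,GeHeJu26}, and Georgiadis, Kim and Tzavaras \cite{GKT} proved that at most one weak solution has bounded fluxes. These results would give global well-posedness for smooth data if smooth solutions persisted. We prove that they need not persist, even on the circle.

The concentrations $\cc=(c_1,\dots,c_n)$, with $c_i\ge0$ and $\sum_ic_i=1$, and the molar fluxes $J_i$ satisfy
\begin{equation}\label{MS}
\del_tc_i+\nabla\cdot J_i=0,\qquad
\nabla c_i=-\sum_{j\ne i}\frac{c_jJ_i-c_iJ_j}{D_{ij}},\qquad \sum_{i=1}^nJ_i=0,
\end{equation}
where the $D_{ij}=D_{ji}>0$ are constants.

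Global smooth solutions for large data are known under structural assumptions. Boudin, Grec and Salvarani \cite{BGS12} treated three species with two equal coefficients. Bothe recently covered all ternary mixtures \cite{Bo26b}, and any number of species when the frictions $1/D_{ij}$ are additive \cite{Bo26a} or multiplicative \cite{Bo26c}. For general coefficients, weak solutions are partially regular \cite{BRZ22} and satisfy the entropy equality \cite{BGT25}.

Singularities are known for other parabolic systems. See \cite{StJo95} for dimensions $d\ge3$, and the work of Mooney \cite{Mo17,Mo18} for $d=2$, from which we borrow the use of spiraling self-similar solutions. In such examples one may prescribe a solution and fit the coefficients to it. In \eqref{MS} the nonlinearity is given, and only finitely many constants are free. On the line there is the further obstacle that \eqref{MS} has no exactly self-similar singularity (section \ref{sec:disc}).

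Our proof has three ingredients. (i) Dilute species attached to abundant ones make the friction between the latter depend on their Lagrangian labels, and with this freedom there is a spiraling singularity. (ii) Diffusion erases the dilute profiles at small scales. We show that a cluster of tightly bound species, whose members are shaken against each other, rebuilds a prescribed profile at every scale. (iii) The shaking can be supplied by friction with other clusters, so that the mixture is closed and finite.

The plan is as follows. Section \ref{sec:formal} explains the mechanism and section \ref{sec:results} states the results. Section \ref{sec:linear} contains the linear theory. The three ingredients are established in sections \ref{sec:carriers}, \ref{sec:clusters} and \ref{sec:limit}. They are assembled in section \ref{sec:glue}, and the solution is transferred to the torus in section \ref{sec:torus}.

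\section{Formal structure of the one-dimensional system}\label{sec:formal}

\subsection{Potentials}
Put $\{U,V\}=U_tV_x-U_xV_t$. Let $m_\alpha>0$ and $N>0$, and let $\cQ$ be a quadratic form on $\R^n$ with $\del_\alpha\del_\beta\cQ>0$ for $\alpha\ne\beta$. Suppose that $U_{\alpha,x}>0$ and
\begin{equation}\label{net}
m_\alpha U_{\alpha,xx}=\{U_\alpha,\del_\alpha\cQ(U)\},\qquad \sum_\alpha m_\alpha U_\alpha=Nx .
\end{equation}
Then $c_\alpha=m_\alpha U_{\alpha,x}/N$ and $J_\alpha=-m_\alpha U_{\alpha,t}/N$ solve \eqref{MS} with $D_{\alpha\beta}=m_\alpha m_\beta/(N\del_\alpha\del_\beta\cQ)$.

\subsection{Carriers and patterns}
A species $V$ of negligible mass that is bound to $U_i$ satisfies $\{V,U_i\}=0$, so $V=g(U_i)$. Friction between $g(U_i)$ and $\tilde g(U_j)$ transmits the force $g'(U_i)\tilde g'(U_j)\{U_i,U_j\}$. The abundant species, which we call \emph{carriers}, therefore obey formally
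\[
U_{i,xx}=\sum_{j\ne i}G_{ij}(U_i,U_j)\{U_i,U_j\},
\]
where $G_{ij}$ is a positive sum of products. (Without the terms $m_\alpha U_{\alpha,xx}$, the system resembles the kinetic equation of a soliton gas \cite{El03}.)

\subsection{Clusters}
Let $\mu,D,\ell>0$ and $\Phi_x>0$. For $V=\Phi-\mu\ell P(z,t)$, with $z=\Phi/\ell-\beta(t)$ and $r=P_z$, the chain rule gives
\begin{equation}\label{chain}
\mu D\ell^2V_{xx}=\{V,\Phi\}\quad\Longleftrightarrow\quad
P_t-\beta'P_z=-D\,\del_z\big[(1-\mu r)\Phi_x\big].
\end{equation}
A \emph{cluster} is a finite family of species $V_k$, and $\av{\cdot}$ denotes the mean over its members. Take $\ell=1$ and $\Phi_k=T+\mu x+\beta_k(t)$, where $T=\av{V_k}$. The \emph{offsets} $\beta_k$ represent external forces. Then $x=\av{P_k}-\av{\beta_k}/\mu$ and $\Phi_{k,x}=1/\av{r_k}$, so
\begin{equation}\label{cl}
\del_tr_k-\beta_k'\,\del_zr_k=-D\,\del_z^2\Big[\frac{1-\mu r_k}{R}\Big],\qquad R=\av{r_k}.
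\end{equation}
If $\beta_k(0)=P_k(0,0)=0$, then $T(x,0)=g(x)$, where
\begin{equation}\label{pattern}
g=\bar P^{-1}-\mu\,\mathrm{id},\qquad \bar P(z)=\int_0^zR(z',0)\,dz' .
\end{equation}
We say that the cluster \emph{emits} $g$. If it is bound to $U_i$ and $\ell$ is small, then from the scale of the carriers it looks like the single species $g(U_i)$.

\section{Description of results}\label{sec:results}

Let $\HH=(\R\times(-\infty,0])\setminus\{(0,0)\}$ and $\varrho=(x^2-t)^{1/2}$.

\begin{definition}
Fix $\lambda>1$. A function on $\HH$ is \emph{$k$-homogeneous} if $u(\lambda x,\lambda^2t)=\lambda^ku(x,t)$. The same term applies to functions of $x$ or of $t$ alone. A \emph{pattern} is a $1$-homogeneous function $g(x)$ with continuous positive derivative for $x\ne0$. It is called smooth if it is smooth for $x\neq0$.
\end{definition}

\begin{theorem}\label{thm:dss}
There exist $n$, constants $D_{ij}=D_{ji}>0$, a number $\lambda>1$ and a $0$-homogeneous solution $\cc^*\in C^\infty(\HH)$ of \eqref{MS}, with $c_i^*>0$, such that $\cc^*(\cdot,0)$ is not constant on $(0,\infty)$.
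\end{theorem}

\begin{theorem}\label{thm:torus}
For these coefficients and every $d\ge1$ there are $T>0$ and a solution $\cc=\cc(x_1,t)$ of \eqref{MS} on $\T^d\times[0,T)$ such that:
\begin{itemize}
\item[(i)] $\inf c_i>0$ for all $i$, and $\cc$ is smooth on $\T^d\times[0,T]$ outside $\{x_1=0,\ t=T\}$;
\item[(ii)] $\cc(x_1,T)$ has no limit as $x_1\downarrow0$;
\item[(iii)] $\|\nabla\cc(t)\|_\infty$ and $\|J(t)\|_\infty$ are comparable to $(T-t)^{-1/2}$ as $t\uparrow T$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor}
There are smooth positive data on $\T^3$ for which no global weak solution of \eqref{MS}, in the sense of \cite[Definition 1]{GKT}, is continuous or has bounded fluxes.
\end{corollary}

\section{Linear estimates}\label{sec:linear}

Norms of homogeneous functions are taken over $\{1\le\varrho\le\lambda^2\}$, and H\"older norms are parabolic. We fix $\gamma=1/10$ and a smooth even function $0\le\chi\le1$ that equals $1$ on $[-1,1]$ and is supported in $(-2,2)$.

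\subsection{Estimates for carriers}
Let $X$ be the space of $1$-homogeneous functions in $W^{2,1}_4$. On bounded subsets of $X$,
\begin{equation}\label{Xemb}
\|w_x\|_{C^{1/4}}\le C,\qquad |w(x,t)-w(x,t')|\le C|t-t'|^{5/8}.
\end{equation}
For a matrix function $\bA$ and a backward parabolic cylinder $Q$, let $\bar\bA(x)$ be the time average of $\bA$ in $Q$. Let $\osc(b)$ be the supremum of the means of $|\bA-\bar\bA|$ over cylinders of radius at most $b$ with vertex in $\{1\le\varrho\le\lambda\}$. The next lemma is a one-dimensional version of estimates of Dong and Kim \cite{DoKi11} and Dong \cite{Do12}, and uses Krylov's method \cite{Kr07}.

\begin{lemma}\label{lem:A}
Let $\bA$ and $\bE=\bE^\top$ be $0$-homogeneous, with $|\bA|+\|\bE\|_{C^1}\le M$, and with $\bE\ge1/M$ and $\bE\bA\ge1/M$ as quadratic forms. Let $\Lambda\ge\Lambda(M)$.
\begin{itemize}
\item[(i)] $\del_t+\Lambda\varrho^{-2}-\bA\del_x^2$ is an isomorphism from $1$-homogeneous $W^{2,1}_2$ onto $(-1)$-homogeneous $L^2$.
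\item[(ii)] The same holds with exponent $q\ge4$ if $\osc(b_0)\le\varepsilon(M,q)$. The norm of the inverse depends only on $M,q,b_0,\Lambda$.
\item[(iii)] If $\osc(b)\le Mb^{\nu}$ with $\nu>0$, and $w\in X$ solves $w_t=\bA w_{xx}$, then a H\"older norm of $w_t$ is bounded by $C(M,\nu)\|w\|_X$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $f$ be the image of $w$. Test with $\varrho^{-3}w$ and with $-\varrho^{-1}\bE w_{xx}$ on $\{1\le\varrho\le\lambda\}$. The lateral boundary terms cancel and those at $t=0$ are nonnegative. In $L^2$ norms,
\begin{gather*}
\|w_t\|+\Lambda\|w\|\le C(\|w_{xx}\|+\|f\|),\\
\|w_{xx}\|^2+\Lambda\|w_x\|^2\le C\|f\|^2+C\|w_x\|\big(\|w_x\|+\|w_t\|+\Lambda\|w\|\big).
\end{gather*}
For large $\Lambda$ this is an a priori estimate, and (i) follows by continuity from $\bA=I$.

Now let $w_t-\bA w_{xx}=f$ on a cylinder $Q_b$ so small that $\bE$ can be frozen. Let $\tilde w$ solve $\tilde w_t=\bar\bA\tilde w_{xx}$ with the parabolic boundary values of $w$. The functions $\tilde w_t-\mathrm{const}$ and their time derivatives solve the same equation. Interior $W^{2,1}_2$ estimates therefore bound the Lipschitz norm of $\tilde w_t$ by its mean oscillation. Combining this with the $L^2$ estimate for $w-\tilde w$, we find for the mean square oscillation $\Omega(b)$ of $w_t$ on $Q_b$
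\[
\Omega(\vartheta b)\le C\vartheta^2\Omega(b)+\frac{C}{\vartheta^{3}|Q_b|}\int_{Q_b}\big(|f|^2+|\bA-\bar\bA|^2|w_{xx}|^2\big),\qquad 0<\vartheta<\tfrac12 .
\]
Since $|w_{xx}|\le C(|w_t|+|f|)$, the Fefferman--Stein inequality gives the local $L^q$ estimate, and with it (ii). In (iii) we then have $w_{xx}\in L^q$ for all $q$. The last mean is $O(b^{\nu/4})$, and Campanato's iteration applies.
\end{proof}

\subsection{Estimates for clusters}
We use the variables $y=z/\sqrt{-t}$ and $s=-\ln(-t)$. Homogeneity of order $0$ means periodicity in $s$ with period $S=2\ln\lambda$. Primes on functions of $(y,s)$ denote $\del_y$, and $\iint$ is taken over $\R\times(0,S)$. Put
\[
\cD=-t\del_t=\del_s+\tfrac y2\del_y,\qquad W_L=(1+y^2/L^2)^{1/4},\qquad \|f\|^2=\iint W_1f^2,\qquad [r]=\frac1S\int_0^Sr(0,s)\,ds .
\]
Let $\cL$ be the space of periodic $f$ with $\|f\|<\infty$. Let $\cW$ be the space of periodic $r$ with finite norm $\|r'\|+\|r''\|+\|\cD r\|+|[r]|$. Note that $\cD\ln\varrho=-\frac1{2(1+y^2)}$.

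We have $(\cD r)'=(\cD+\frac12)r'$, $yW_L'\le\frac12W_L$ and $|W_L'|\le W_L/L$. Integration by parts gives, for $L\ge1$,
\begin{align}
\frac18\iint W_Lr'^2&\le-\iint \cD r\,(W_Lr')' &&(r\in\cW+\R\ln\varrho),\label{energy}\\
\iint W_Lr'^4&\le C\|r\|_\infty^2\iint W_L(r''^2+r'^2).\label{GN}
\end{align}

\begin{lemma}\label{lem:emb}
For $r\in\cW$, both $\sup_s\int W_1r'^2\,dy$ and $(\iint W_1^2r'^4)^{1/2}$ are at most $C\|r\|_\cW^2$. The embedding $\cW\subset C^\gamma$, which includes $t=0$, is compact. So is the map $r\mapsto r'\in L^4(W_1)$.
\end{lemma}

\begin{proof}
The computation leading to \eqref{energy}, on subintervals of $s$, gives the first bound. Thus $W_1^{1/2}r'\in L^\infty L^2\cap L^2H^1\subset L^2\cap L^6$, which gives the second. The last assertion follows from local compactness and the spare factor $W_1$. By homogeneity, $|t|^{1/4}(r_t^2+r_z^2+r_{zz}^2)$ is integrable over $\{1<|z|<\lambda^2,\ -1<t<0\}$. Hence $r\in W^{2,1}_q$ there for every $q<8/5$, and $r$ is H\"older continuous with any exponent below $1/8$.
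\end{proof}

\begin{lemma}\label{lem:B}
Let $\bA(s)$ be a measurable periodic family of linear operators on vector functions of $y$. Suppose that $\|\bA(s)\|\le M$ and $\bA(s)\ge1/M$ in $L^2(W_L)$, where $L\ge L(M)$. Then
\[
r\mapsto(\cD-\bA\del_y^2)(r+[r]\ln\varrho)
\]
is an isomorphism from $\cW$ onto $\cL$. Its bounds do not depend on the number of components.
\end{lemma}

\begin{proof}
Given $f\in\cL$, consider $(\cD+\frac12)u=(\bA u'+f)'$. The computation \eqref{energy} shows that its period map is a contraction of $L^2(W_L)$. The periodic solution satisfies $\|u\|+\|u'\|\le C\|f\|$. Up to a constant, $u$ has exactly one primitive $\tilde r$ with $\cD\tilde r=\bA u'+f$. This primitive changes by a constant over a period, so it lies in $\cW+\R\ln\varrho$. The free constant is fixed by the required form.
\end{proof}

\subsection{The degree of a system}\label{sec:degree}
We turn each system below into a fixed point equation $\xi=\cF(\xi)$ in the same way. We freeze $\xi$ in the coefficients and lower order terms, and invert the leading part by Lemma \ref{lem:A} or \ref{lem:B}. For this, the term with $\Lambda$, or with $[r]$, is first added to both sides. A finite-dimensional condition $\mathfrak c=0$ accompanying a parameter $a$ is written $a=a-\mathfrak c$.

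If $\xi_j\rightharpoonup\xi$, then \eqref{Xemb} and Lemma \ref{lem:emb} show that the frozen operators converge strongly and the right-hand sides converge in norm. The inverses are uniformly bounded, so $\cF(\xi_j)\to\cF(\xi)$ and $\cF$ is compact. The \emph{degree} of the system is the Leray--Schauder degree of $I-\cF$. It does not depend on $\Lambda$. A solution with invertible linearization is called \emph{nondegenerate}, and has index $\pm1$.

\section{The carriers}\label{sec:carriers}

Let $e_\vartheta=(\cos\vartheta,\sin\vartheta)$ and $\theta_i=e_{2\pi i/N}$. Given $\lambda$ and $N$, let $\Lambda_0$ be admissible in Lemma \ref{lem:A} for all scalar coefficients in $[\frac1{2N},\frac2N]$, and put $\del_*=\del_t+\Lambda_0\varrho^{-2}$. Terms with $\del_*$ serve only to enforce the constraint in \eqref{net}.

\begin{proposition}\label{prop:car}
There are $\omega\in(0,1)$, $\lambda=e^{2\pi/\omega}$, an integer $N$ and functions $f_{ij}(x,p;a)=f_{ji}(x,-p;a)$ with the following properties. They are affine in $a\in\R^m$, positive for small $a$, smooth for $(x,p)\ne0$, invariant under $(x,p)\mapsto\lambda(x,p)$, and equal to a constant $f_0$ for large $|p/x|$. The system
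\begin{equation}\label{car0}
w_{i,xx}=\sum_{j\ne i}f_{ij}(x,w_i-w_j;a)\,(w_i-w_j)_t+\del_*\sum_jw_j,\qquad 1\le i\le N,
\end{equation}
together with $m$ affine conditions, has a smooth nondegenerate solution $(w^0,0)\in X^N\times\R^m$. It has the form $w_i^0=\theta_i\cdot Z$, and:
\begin{itemize}
\item[(a)] $w^0_{1,x}(\cdot,0)$ is not constant on $(0,\infty)$;
\item[(b)] $Z(0,t)\neq0$, and its argument has nonzero derivative and makes one turn per period;
\item[(c)] for each $i$, the functions $\sum_{j\ne i}g_j\big((w_j^0-w_i^0)(0,t)\big)$, with $g_j$ $1$-homogeneous and smooth away from $0$, are dense in the $1$-homogeneous $H^1$ functions of $t$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: a rotating medium.}
Let $O_\vartheta$ be the rotation by $\vartheta$, let $\JJ=O_{\pi/2}$ and $v=(1,1)$, and put $B(x)=O_{\omega\ln|x|}\diag(1,4)O_{-\omega\ln|x|}$. Let $F\in H^1(0,\infty)$ solve $F''=BF$ with $F(0)=v$. Since $|F|''\ge|F|$, we have $|F|+|F'|\le Ce^{-x}$. As $\omega\to0$, $F\to(e^{-x},e^{-2x})$ in $C^1$. For $x\ge0$ define
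\[
\sV=\int_0^\infty e^{k^2t}O_{-\omega\ln k}F(kx)\,dk,\quad
\mathsf G=-\frac1\omega\JJ(xB\sV+2t\sV_x),\quad
Z=(I+\omega\JJ)^{-1}(x\mathsf G+2t\sV).
\]
Then $\sV_{xx}=B\sV_t$ and $x\sV_x+2t\sV_t=(\omega\JJ-I)\sV$. Differentiation gives $Z_t=\sV$, $Z_x=\mathsf G$ and
\begin{equation}\label{euler}
Z_{xx}=BZ_t,\qquad xZ_x+2tZ_t=Z+\omega\JJ Z,\qquad |Z_x|\le C/\omega .
\end{equation}
The function $Z$ is smooth up to $t=0$ for $x>0$, and we extend it evenly. As $\omega\to0$, the values of $\varrho\,O_{-\omega\ln\varrho}Z_t$ stay in a compact subset of the open first quadrant. At $(0^+,-1)$,
\begin{equation}\label{centre}
Z\to-\sqrt\pi\,v,\qquad Z_t\to\tfrac12\sqrt\pi\,v,\qquad \omega Z_x\to(2,-1).
\end{equation}

\emph{Step 2: removing the corner at $x=0$.}
Choose a smooth $\pi$-periodic $k_0>0$ with $\int_0^\pi e_\vartheta\otimes e_\vartheta\,k_0\,d\vartheta=\diag(1,4)$. Let $k_1,k_2\ge0$ be narrow $\pi$-periodic bumps at the directions of $(1,0)$ and $(3,-2)$. Let $\psi\ge0$ be a bump in $(1,2)$ with integral one. For $h,a_1,a_2>0$ put
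\[
f(\vartheta,x,p)=\chi\Big(\frac x{hp}\Big)+\Big(1-\chi\Big(\frac x{hp}\Big)\Big)k_0(\vartheta-\omega\ln|x|)
+\frac1h\psi\Big(\frac{|x|}{h|p|}\Big)\sum_{j=1}^2a_jk_j(\vartheta-\omega\ln|p|),
\]
and consider
\begin{equation}\label{Zeq}
Z_{xx}=\bB(x,Z)Z_t,\qquad \bB(x,Z)=\int_0^\pi e_\vartheta\otimes e_\vartheta\,f(\vartheta,x,e_\vartheta\cdot Z)\,d\vartheta .
\end{equation}
Under the second relation in \eqref{euler}, this is an ordinary differential equation on the line $t=-1$. The function of Step 1 solves it for $x\ge Ch$. Continue that solution down to $x=0$. As $h\to0$, its slope at $0$ tends, locally uniformly in $(a_1,a_2)$, to
\[
Z_x-\sum_ja_j\int_0^\pi e_\vartheta\,(e_\vartheta\cdot Z_t)\,|e_\vartheta\cdot Z|\,k_j(\vartheta-\omega\ln|e_\vartheta\cdot Z|)\,d\vartheta ,
\]
evaluated with the values of Step 1 at $(0^+,-1)$. For small $\omega$, the two integrals point nearly along $(1,0)$ and $(3,-2)$. By \eqref{centre}, $Z_x$ lies in the open cone they span. Brouwer's theorem therefore gives bounded $a_1,a_2>0$ for which the slope vanishes. We obtain a smooth even solution of \eqref{Zeq}. As $h\to0$, the functions $Z$, $xZ_x$ and $Z_t$ converge uniformly to those of Step 1.

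\emph{Step 3: level sets.}
Put $E=e^{\pi/(8\omega)}$. Call a unit vector $e$ \emph{admissible} at $(x,t_0)$ if its angle with $O_{\omega\ln\varrho_0}v$ is at most $\pi/8$, where $\varrho_0=\varrho(x,t_0)$. Let $p(t)=e\cdot Z(x,t)$. For small $\omega$, and then small $h$, we claim:
\begin{equation}\label{level}
\text{the other roots of $p(t)=p(t_0)$ form a sequence $t_j$, $j\ge1$, with }\varrho(x,t_j)\ge2^{j-1}E\varrho_0 .
\end{equation}
Indeed, $p_t\ge c/\varrho$ while $\varrho_0/E\le\varrho\le E\varrho_0$. Times with $\varrho<\varrho_0/E$ occur only if $|x|<\varrho_0/E$, and then $|p(t_0)|\ge\varrho_0>C\varrho/\omega\ge|p(t)|$. At a root with $\varrho>E\varrho_0$, both $|p|$ and $|xZ_x|$ are $O(\varrho/(\omega E))$. So $e$ is nearly orthogonal to $Z$, and \eqref{euler} gives $2tp_t=(1+o(1))\,\omega\,e\cdot\JJ Z$. These roots are simple, and $Z$ turns by nearly $\pi$ between consecutive ones. This proves \eqref{level}. The argument is stable under $C^1$-small changes of $Z$.

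Suppose that $\phi$ is continuous and $(-2)$-homogeneous, and that
\begin{equation}\label{orth}
\int_\HH\phi\;\psi_0(x,e\cdot Z)\,e\cdot Z_t=0\qquad\text{for all }\psi_0\in C_c^\infty(\{x\ne0\}).
\end{equation}
By the area formula, $\sum_{j\ge0}\pm\phi(x,t_j)=0$ for almost every level. Hence
\begin{equation}\label{small}
\varrho^2|\phi|\le2E^{-2}\sup\varrho^2|\phi|\qquad\text{wherever $e$ is admissible.}
\end{equation}

\emph{Step 4: finitely many directions.}
The linearization of \eqref{Zeq} is Fredholm by Lemma \ref{lem:A}. Its cokernel consists of smooth $(-2)$-homogeneous solutions $\phi$ of the adjoint equation. Allow the additional terms $e\otimes e\sum_{k\in\mathbb Z}\psi_0(\lambda^kx,\lambda^ke\cdot Z)$ in $\bB$, with $e=e_\vartheta$ and $\vartheta\in\frac\pi{16}\mathbb Z$. If $\phi$ annihilates all these variations, then each $e\cdot\phi$ satisfies \eqref{orth}. Two of these directions are admissible at every point, so \eqref{small} gives $\phi=0$. Thus finitely many variations span the cokernel.

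Let $N$ be a large multiple of $16$, and replace the integral in \eqref{Zeq} by its Riemann sum over $\frac\pi N\mathbb Z$. The error is $O(N^{-2})$. The implicit function theorem gives a nearby solution, again called $Z$, after a change of size $O(1/N)$ in the functions $f(\vartheta,\cdot)$. By Schauder estimates it is $C^1$-close to the previous one.

For $i\ne j$ there is a unique $\vartheta\in\frac\pi N\mathbb Z\cap[0,\pi)$ with $\theta_i-\theta_j=2(\theta_i\cdot e_\vartheta)e_\vartheta$. Put
\[
f_{ij}(x,p;0)=\frac\pi{2N}\,f\Big(\vartheta,x,\frac p{2\theta_i\cdot e_\vartheta}\Big).
\]
Then $w^0_i=\theta_i\cdot Z$ solves \eqref{car0}. Let $(\phi_i)$ lie in the cokernel of the linearization of \eqref{car0} and annihilate the analogous variations of all $f_{ij}$. Then \eqref{small} applies to each $\phi_i-\phi_j$. At any point, two vertices $\theta_i$ are joined by at most eight reflections in admissible directions. So all $\phi_i$ coincide. They then solve the adjoint of $N\del_*-\del_x^2$, and vanish by Lemma \ref{lem:A}. We take as $a$ the coefficients of finitely many variations spanning the cokernel. The $m$-dimensional kernel is removed by $m$ affine conditions.

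\emph{Step 5: the three properties.}
Parts (a) and (b) hold for the spiral of Step 1 and persist. For (c), use the norm $(\int\beta'^2dt)^{1/2}$ over one period. Split $\beta$ by a fixed partition of unity in $\omega\ln\varrho$, so that on the support of each piece $\beta_e$ one direction $e$ parallel to some $\theta_j-\theta_i$ is admissible. By Hardy's inequality the pieces have norm at most $C\|\beta\|$, with $C$ independent of $\omega$.

With $p=e\cdot Z(0,\cdot)$, define a $1$-homogeneous $g$ by $g(p(t))=\beta_e(t)$ on that support, and by zero for other values of $p$. We have $\int g'(p)^2p_t^2\,dt=\int g'(p)^2|p_t|\,dp$. By \eqref{level}, the other roots contribute at most $C/E$ times as much as the root in the support. Thus $\beta$ is represented up to an error $CE^{-1/2}\|\beta\|\le\frac12\|\beta\|$. Iterating, and then smoothing the functions $g$, proves (c).
\end{proof}

From now on $\omega$, $\lambda$ and $N$ are fixed.

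\section{The clusters}\label{sec:clusters}

With $\beta_k=\sqrt{-t}\,h_k(s)$, system \eqref{cl} reads
\begin{equation}\label{cls}
\cD r_k-(\del_sh_k-\tfrac12h_k)\,r_k'=-D\Big[\frac{1-\mu r_k}R\Big]'',\qquad R=\av{r_k}.
\end{equation}

\begin{proposition}\label{prop:cl}
Let $g_*$ be a smooth pattern. There are $D,\mu>0$, a finite set of members, smooth periodic offsets $h_k=h_k^0+\sum_{j=1}^ma_jh_k^j$ and $m$ affine conditions on $(r,a)$, such that \eqref{cls} with these conditions has a nondegenerate solution with $r_k\in\cW$ and $a=0$. The conditions involve $r$ only through integrals against test functions. The solution satisfies
\begin{equation}\label{pos}
\mu\sup|r_k|<\tfrac12,\qquad \mu\sup r_k^2<\inf R .
\end{equation}
The emitted pattern $g$ can be made to satisfy any prescribed positive bound on $\|g'-g_*'\|_{C^\gamma}$.
\end{proposition}

The idea is to make $R$ nearly vanish at one point. Then $D/R$ is close to a Dirac mass, and each member is modified only where it passes that point. Rapidly varying offsets decide where this happens. They also superpose the profiles produced earlier in such a way that $R$ stays nearly zero there.

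\begin{proof}
We choose $M$ large and then $\sigma\gg\kappa\gg\epsilon\gg\mu\gg1/K$, each small in terms of its predecessors. A subscript on $C$ shows the last of these parameters on which it depends, and $C$ alone depends only on $g_*$ and $M$. Set $D=\kappa\sqrt\epsilon/\pi$. Until the last paragraph we replace $r_k(y,s)$ by $r_k(y-h_k,s)$, so that \eqref{cls} becomes
\begin{equation}\label{own}
\cD r_k=-\big[(1-\mu r_k)\,A(\cdot-h_k)\big]'',\qquad A=D/R,\qquad R=\av{r_k(\cdot+h_k)}.
\end{equation}

\emph{Step 1: the offsets.}
Let $r_*=(g_*^{-1})'$. Let $\nu$ be a smooth probability density that is positive exactly on $(-3,3)$. Put $\chi_\kappa=\chi(y/\kappa^2)$ and
\begin{gather*}
\mathsf N=\int r_*\big((y+h)e^{-s/2}\big)\nu(h)\,dh,\qquad
\Gamma_\pm=\frac1{-t}\int_0^z(z-u)\big(r_*(u)\pm M\sgn u\big)\,du,\\
r_\pm^0=\big((1-\chi_\kappa)\Gamma_\pm\big)'',\qquad \phi_\pm=\tfrac y2\chi_\kappa'\Gamma_\pm,\qquad \phi_0=\tfrac12y^2\chi_\kappa .
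\end{gather*}
Then $|r^0_\pm|\le C$ and $\cD r_\pm^0=-\phi_\pm''$. Also $r_\pm^0=r_*\pm M\sgn$ for $|y|\ge2\kappa^2$. For a number $p$ and a polynomial $\pp$ in $y$ of degree at most two, with coefficients depending on $s$, let $\varphi=\chi\,(y^2-\mathsf N+\pp)$ and
\begin{equation}\label{nu}
\nu_\pm[\pp,p]=\nu\pm\frac{\varphi'(-y)}{2M}+\frac1\kappa\Big(\phi_\pm+p\phi_0-\chi\,\frac{\int(\phi_\pm+p\phi_0)\,dy}{\int\chi\,dy}\Big).
\end{equation}
The last term is $O(\kappa^3)$, and its derivatives up to order two are $O(\kappa)$ in $L^1$. For $M$ large and $|\pp|,|p|\le1$, these are probability densities with $\nu_\pm\ge\nu/2$.

The members are $k=(\pm,l,j)$ with $K<l\le2K$ and $1\le j\le K$. The unknowns are $r_k\in\cW$ and $p_k\in\R$, with $|r_k-r^0_\pm|\le\sigma$ and $|p_k|\le1$. Put $\nu_k=\nu_\pm[\pp,p_k]$ and
\[
\bar R(y,s)=\Big\langle\int r_k(y+h,s)\,\nu_k(h,s)\,dh\Big\rangle .
\]
If we replace $r_k$ by $r_*\pm M\sgn$ and drop the last term of \eqref{nu}, then $\bar R$ becomes $(1-\chi)\mathsf N+\chi\,(y^2+\pp)$. The true $\bar R$ is affine in $\pp$ and differs from this by $O(\sigma)$ in $C^2(\R)$. So for each $s$ there is a unique $\pp=O(\sigma)$ with
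\begin{equation}\label{jet}
\bar R=\epsilon+y^2+O(y^3)\qquad\text{at }y=0 .
\end{equation}
We always use this $\pp$. Then $\bar R\ge\epsilon+c\min(y^2,1)$, $|\bar R'|\le C$ and $|\bar R'''|\le C_\kappa$. Finally, let $h_k(s)$ be the quantile of $\nu_k(\cdot,s)$ at the level
\[
\frac1K+2\Big(1-\frac2K\Big)\operatorname{dist}\Big(\frac{ls}S+\frac jK,\mathbb Z\Big).
\]
These offsets are periodic, belong to $H^1$, and satisfy $|h_k|\le3$.

\emph{Step 2: a homotopy and a uniform bound.}
For $0\le\theta\le1$ consider
\begin{equation}\label{hom}
\cD r_k=-\theta\big[(1-\mu r_k)A(\cdot-h_k)\big]''+(1-\theta)\big(\mu r_k-\kappa\nu_\pm[0,p_k]\big)'',\qquad [r_k]=0,
\end{equation}
on the closure of the open set
\begin{equation}\label{dom}
\|r_k-r_\pm^0\|_\infty<\sigma,\qquad |p_k|<1,\qquad \|R-\bar R\|_\infty<\mu .
\end{equation}
With $r_k$ evaluated at $y+h_k$,
\[
F_k:=-\Big[\frac{1-\mu r_k}R\Big]''=\frac{\mu r_k''}R+\frac{(1-\mu r_k)R''}{R^2}-\frac{2\mu r_k'R'}{R^2}-\frac{2(1-\mu r_k)R'^2}{R^3}.
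\]
Here $R''=\av{r_k''}$, $\mu\ll\epsilon$ and $W_L(y+h_k)/W_L(y)=1+O(1/L)$. So the leading part of \eqref{hom} satisfies the hypotheses of Lemma \ref{lem:B}, uniformly in $K$ and $\theta$. Young's inequality gives
\[
\av{F_kr_k''}\ge\frac\mu{2R}\av{r_k''^2}-C\frac{R'^4}{R^4}-C_\epsilon\mu^2\av{r_k'^4}.
\]
Multiply by $DW_L$ and integrate. By \eqref{GN}, the last term contributes at most
\[
C_\epsilon\mu^2\Big\langle\iint W_L(r_k''^2+r_k'^2)\Big\rangle .
\]
In the middle term write $R'=\bar R'+(R-\bar R)'$. The derivatives of $R$ and $\bar R$ are averages of translates of those of the $r_k$, and $|R-\bar R|\le\mu$. So \eqref{GN} gives the same bound for the part with $R-\bar R$. The part with $\bar R$ is at most $C_\epsilon+CD\av{\iint W_Lr_k'^2}$, because $R\ge c$ for $|y|\ge1$.

Insert this in \eqref{energy}. All these terms except the constant are absorbed, and so are the terms of relative size $1/L$ when $L$ is large. Hence $\av{\|r_k\|_\cW^2}\le C_\mu$. This bounds $R''$ in $\cL$ and $R'$ in $L^4(W_1)$. Lemma \ref{lem:B} for each single equation, with \eqref{GN}, then gives
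\begin{equation}\label{bound}
\max_k\|r_k\|_\cW\le C_\mu .
\end{equation}

\emph{Step 3: averaging.}
Take a sequence of solutions with $K\to\infty$. Along a subsequence, $\theta$, $\pp$ and $\bar R$ converge locally uniformly, and $A\rightharpoonup\sA$ weakly$^*$, where $|\sA-D/\bar R|\le C_\epsilon\mu$.

For a fixed integer $q\ne0$, the functions $e^{2\pi iqls/S}$ are orthogonal in $l$. By Bessel's inequality and a diagonal argument, we can discard $o(K)$ values of $l$ so that $Ae^{2\pi iqls/S}\rightharpoonup0$ along all the remaining ones, for every $q\ne0$. Call the remaining members \emph{good}.

Consider good members with $r_k\rightharpoonup r$ and $p_k\to p$. For a test function $\psi$, approximate $\psi(y+h_k,s)$ uniformly by trigonometric polynomials in the phase $ls/S+j/K$. Only the constant term survives in the limit, so $A(\cdot-h_k)\rightharpoonup\nu_\pm[\pp,p]*\sA$. Since $r_k\to r$ uniformly,
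\begin{equation}\label{avg}
\cD r=\mu(\tilde br)''-b'',\qquad [r]=0,
\end{equation}
where
\[
\tilde b=\theta\,\nu_\pm[\pp,p]*\sA+1-\theta,\qquad b=\theta\,\nu_\pm[\pp,p]*\sA+(1-\theta)\kappa\,\nu_\pm[0,p].
\]
Here $\tilde b\ge c_\epsilon$, and each derivative of $\tilde b$ is bounded by $C_\kappa$.

By \eqref{jet}, $\chi\sA$ tends to $\kappa$ times the Dirac mass as $\epsilon\to0$, uniformly in $s$. For the remainder put $\Upsilon=\|\sA'\mathbf 1_{|y|\ge1}\|$, which is finite by \eqref{bound}. Applying \eqref{energy} to \eqref{avg} gives $\|r'\|\le C_\kappa(1+\Upsilon)$ for every good limit. On bounded sets the $r_k'$ converge strongly, the other members form a vanishing fraction, and $|A'|\le CD|R'|$ for $|y|\ge1$. Hence $\Upsilon\le C_\kappa D(1+\Upsilon)$, and so $\Upsilon\le C_\kappa\sqrt\epsilon$. Consequently, for each $q\ge1$,
\begin{equation}\label{head}
\big\|\del_y^q(\nu_\pm*\sA-\kappa\nu_\pm)\big\|\to0\qquad\text{as }\epsilon\to0 .
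\end{equation}
The same holds for the derivatives of $\nu_\pm$ with respect to $\pp$ and $p$.

\emph{Step 4: the averaged equation.}
For $f,f',f''\in\cL$, let $If\in\cW$ solve $\cD(If)=f-[f]/(1+y^2)$ with $[If]=0$. It exists and is bounded in terms of these three norms, since
\[
(\cD+\tfrac12)^{-1}u=\int_0^\infty e^{-\tau/2}u(ye^{-\tau/2},s-\tau)\,d\tau .
\]
We claim that if $v\in\cW$, $[v]=0$ and $\cD v=\mu(\tilde bv)''+f+\mu f_1$, then as $\mu\to0$
\begin{equation}\label{inv}
|[f]|+\|v-If\|_{C^\gamma}+\|(v-If)'\|\le o(1)\,\mathsf F,\qquad \mathsf F=\|f\|+\|f'\|+\|f''\|+\|f_1\|.
\end{equation}
Indeed, $\Delta=v-If+2[f]\ln\varrho$ satisfies $\cD\Delta=\mu\tilde b\Delta''+\mu f_2$ with $\|f_2\|\le C_\kappa(\mathsf F+\|v\|_\infty+\|v'\|)$. By \eqref{energy},
\[
\|\Delta''\|\le C_\epsilon\|f_2\|,\qquad \|\Delta'\|+\|\cD\Delta\|\le C_\epsilon\sqrt\mu\,\|f_2\| .
\]
By the compactness in Lemma \ref{lem:emb}, the left side of \eqref{inv} is $o(1)\|f_2\|$. The terms with $v$ in $f_2$ are then absorbed.

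Two consequences follow. First, \eqref{avg} has at most one solution $(r,p)$ for given $\theta,\pp,\sA$ and sign. For the difference of two solutions has $f=-(p-\hat p)\del_pb''$ and $\mathsf F\le C_\epsilon|p-\hat p|$, while $[\del_pb'']$ is close to $\phi_0''(0)=1$.

Second, \eqref{nu} and \eqref{head} give $-b''=\cD r^0_\pm-p\phi_0''+O(\kappa)$, with two derivatives in $\cL$. The function $I\phi_0''$ is even, independent of $s$ and of size $O(|\ln\kappa|)$. So \eqref{inv} gives
\begin{equation}\label{close}
|p|\le C\kappa,\qquad \|r-r_\pm^0\|_\infty+\big\|(r-r_\pm^0)|_{t=0}\big\|_{C^\gamma}\le C\kappa|\ln\kappa| .
\end{equation}

\emph{Step 5: existence.}
By uniqueness, all good members of one sign converge uniformly to the same $(r_\pm,p_\pm)$. For fixed $l$ and $s$, the mean over $j$ in $R$ is a Riemann sum. Thus $R-\bar R\to0$ uniformly. Then $A$ converges locally uniformly, so every member may be counted as good. With \eqref{close}, this shows that for large $K$ no solution of \eqref{hom} lies on the boundary of \eqref{dom}.

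For $\theta=0$ the system is affine. By Step 4 it has a unique solution, which lies in \eqref{dom}. By \eqref{bound} and homotopy invariance of the degree, there is a solution for $\theta=1$. It satisfies \eqref{pos}. By \eqref{close}, $R(\cdot,0)$ is close to $r_*$ in $C^\gamma$, so $g'$ is close to $g_*'$.

\emph{Step 6: nondegeneracy.}
Let $\mathbb L$ be the linearization of \eqref{own} with the offsets frozen. Apply Lemma \ref{lem:B} to the system and then to each equation. By Lemma \ref{lem:emb} and Ehrling's inequality for the lower order terms,
\begin{equation}\label{gard}
\max_k\|v_k\|_\cW\le C_\mu\max_k\big(\|(\mathbb Lv)_k\|+\|e^{-|y|}v_k\|\big).
\end{equation}
The same estimate for difference quotients in $y$ gives $\|r_k'\|_\cW\le C_\mu$.

Now let the offsets vary as prescribed in Step 1, and mark variations by dots. Then $\dot h_k=-\nu_k(h_k)^{-1}\int_{-3}^{h_k}\dot\nu_k$, which is bounded uniformly in $K$. The linearization of \eqref{hom} at $\theta=1$ is Fredholm of index zero. Suppose that, along a sequence $K\to\infty$, it has kernel elements with $\max_k(\|v_k\|_\cW+|\dot p_k|)=1$.

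Repeat Step 3 for $A'$ and $\dot A=-D\dot R/R^2$. The good limits $(v,\dot p)$ satisfy
\[
\cD v=\mu(bv)''-\big[(1-\mu r_\pm)\dot b\big]'',\qquad \dot b=\dot\nu_\pm*\sA+\nu_\pm*\dot\sA ,
\]
where $\dot\sA$ is the weak limit of $\dot A$. As in Steps 4 and 5, these limits depend only on the sign, $\dot R$ converges uniformly to the variation of $\bar R$, and every member is good.

Put $\Xi=\max_\pm(\|v\|_\infty+|\dot p|)$ and $\Xi'=\max_\pm\|v'\|$. Then $|\dot\pp|\le C\Xi$. By \eqref{jet}, the variation of $\bar R$ is bounded by $C_\kappa\Xi\min(|y|^3,1)$, and its derivative has norm at most $C_\kappa(\Xi+\Xi')$. Since $D\int_{-2}^2|y|^3(\epsilon+y^2)^{-2}dy\to0$, we get
\[
\dot b''=\dot p\,\phi_0''+O(\kappa\,\Xi)+o(1)(\Xi+\Xi')\qquad\text{as }\epsilon\to0,
\]
with two derivatives in $\cL$. By \eqref{inv},
\[
\Xi\le C\kappa|\ln\kappa|\,\Xi+o(1)(\Xi+\Xi'),\qquad \Xi'\le C_\kappa\Xi+o(1)\,\Xi' .
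\]
Thus $\Xi=\Xi'=0$. So $v_k$, $\dot p_k$ and $\dot h_k$ tend to zero uniformly, which contradicts \eqref{gard} and the normalization.

Fix a large $K$ and return to \eqref{cls}. This equation is smooth in $r_k\in\cW$ and $h_k\in H^1$. Its derivative in $r$ is Fredholm of index zero, and we have just shown that its full derivative is onto. Finitely many smooth variations $h^j$ therefore span the cokernel. By the implicit function theorem we may replace $h$ by nearby smooth offsets $h^0$. Finally, $m$ conditions of the stated form remove the kernel.
\end{proof}

We shall produce the offsets only up to periodic \emph{errors} $e_k(s)$. This means that in the $k$-th equation of \eqref{cls} we replace $R$ by
\begin{equation}\label{err}
R_k(y,s)=\big\langle r_l(y+e_l-e_k,s)\big\rangle_l .
\end{equation}

\begin{lemma}\label{lem:err}
For every sufficiently small closed ball around the solution of Proposition \ref{prop:cl} there is a \emph{tolerance} $\varepsilon>0$ with the following properties.
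\begin{itemize}
\item[(i)] If $e$ is continuous and $\|e\|_\infty\le3\varepsilon$, then \eqref{pos} holds for the $R_k$ throughout the ball, and no solution lies on its boundary.
\item[(ii)] If $e=e^0+\sum_ja_je^j$ with all $\|e^j\|_{H^1}\le\varepsilon$, then the ball contains exactly one solution.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from equicontinuity and compactness, since the centre is the only solution for $e=0$. In (ii), the functions $r_k(\cdot+e_k)$ solve \eqref{cls} with offsets $h+e$. The affine conditions depend smoothly on these functions and on $e$, so the implicit function theorem applies.
\end{proof}

\section{The limit system}\label{sec:limit}

We now let clusters supply each other's offsets. \emph{Primary} clusters produce the friction between the carriers and the offsets of \emph{auxiliary} clusters. The auxiliary clusters are all of one type, fixed in advance, and they produce the offsets of the primary ones. The order of the choices is essential.

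Write $U_i=x+\delta w_i$ with $\delta$ small, and $Y=\frac2N\sum_j\theta_jw_j$. Thus $Y=Z$ for $w=w^0$. Let $x_i(t)$ be the zero of $U_i(\cdot,t)$. Each cluster $A$ is attached to a carrier $i=i(A)$ and uses the time variable
\[
t_i(t)=-\int_t^0U_{i,x}(x_i(t'),t')\,dt' .
\]
For $1$-homogeneous $F$ we put $F|_i=F(x_i(t),t)/\sqrt{-t_i}$, regarded as a periodic function of $s=-\ln(-t_i)$. We write $g_A$ for the pattern \eqref{pattern} of the current state of $A$.

\subsection{The auxiliary type}
Apply Proposition \ref{prop:cl} to the pattern equal to $u$ for $u<0$ and to $u(1+\frac14\cos(\omega\ln u))$ for $u>0$. Fix a ball and a tolerance $\varepsilon_*$ as in Lemma \ref{lem:err}, such that every pattern $g$ from this ball satisfies
\begin{equation}\label{mellin}
|\mathfrak m_+|>|\mathfrak m_-|,\qquad \mathfrak m_\pm=\int_1^\lambda g(\pm\tau)\,\tau^{-2-i\omega}\,d\tau .
\end{equation}

\subsection{The primary clusters}
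For each carrier $i$, use Proposition \ref{prop:car}(c) to approximate each auxiliary offset function $h^j_k$, $j\ge0$, within $\varepsilon_*/4$ in $H^1$. A smooth $1$-homogeneous function is a difference of two patterns. So this involves a finite first list of smooth patterns, each attached to a carrier. Fix a closed ball $\mathcal B_0$ around $(w^0,0)$ that contains no other solution of \eqref{car0}. Take it so small that these approximations hold within $\varepsilon_*/3$ in the maximum norm on all of $\mathcal B_0$.

For $i<j$ and small $\delta\in\lambda^{-\mathbb N}$ put
\[
G^\delta_{ij}(u,v;a)=f_0+\sum_{k\in\mathbb Z}\Big[f_{ij}\Big(u,\frac{u-\lambda^kv}\delta;a\Big)-f_0\Big].
\]
The summands have disjoint supports. So $G_{ij}^\delta$ is positive, smooth for $uv\neq0$, and invariant under multiplication of $u$ or of $v$ by $\lambda$. Moreover $|u\del_uG^\delta_{ij}|+|v\del_vG^\delta_{ij}|\le C/\delta$. Convolve in $\ln|u|$ and $\ln|v|$ with a positive kernel and take Riemann sums. This approximates $G^\delta_{ij}$ in $C^1$ by sums of products $g'(u)\tilde g'(v)$ with positive coefficients, continuous in $a$. The patterns that occur form a finite second list.

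For each entry of the two lists take a primary cluster from Proposition \ref{prop:cl}, with a ball and a tolerance. The equations for the carriers are
\begin{equation}\label{car}
\begin{gathered}
w_{i,xx}=\sum_{j\ne i}G_{ij}\,(U_{j,x}w_{i,t}-U_{i,x}w_{j,t})+U_{i,x}\,\del_*\sum_jw_j,\\
G_{ij}=G_{ji}=\sum_{i(A)=i,\ i(A')=j}\gamma_{AA'}(a)\,g_A'(U_i)\,g_{A'}'(U_j),
\end{gathered}
\end{equation}
with the affine conditions of Proposition \ref{prop:car}. Here the $\gamma_{AA'}\ge0$ are the coefficients just obtained. We make the approximations so accurate that $G_{ij}-G^\delta_{ij}$, as a function of $(u,v)$, has $C^\gamma$ norm at most $\delta$ for all primary states in their balls.

Write \eqref{car} as $w_t=\bA w_{xx}$ plus terms of order zero. By \eqref{Xemb}, in a time $b^2$ the matrix $\bA$ changes by at most
\[
Cb^{1/4}+C\sum_i\min\big(1,b^{5/4}/|U_i|\big)^\gamma .
\]
Hence $\osc(b)\le Cb^{\gamma/4}$, uniformly in $\delta$. As $\delta\to0$, $G_{ij}\to f_{ij}(x,w_i-w_j;a)$ for $x\neq0$. As in section \ref{sec:degree}, the fixed point maps converge uniformly on $\mathcal B_0$ to that of \eqref{car0}.

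Thus, for small $\delta$, system \eqref{car} has degree $\pm1$ on $\mathcal B_0$, and its solutions tend to $w^0$. Summing the equations gives $\sum_jw_j=0$, so Lemma \ref{lem:A}(iii) applies and the convergence holds in $C^1$. We fix $\delta$ so small that the following statements hold.
\begin{itemize}
\item[(P1)] For each solution of \eqref{car}, $Y|_i$ does not vanish, and its argument is a homeomorphism from $\R/S\mathbb Z$ onto the circle.
\item[(P2)] For an auxiliary cluster on carrier $i$ there are numbers $q_k^A$, affine in its parameter $a$, such that
\begin{equation}\label{eaux}
e_k=\sum_{A\text{ primary}}q_k^A\,g_A(U_{i(A)})\big|_i-h_k
\end{equation}
satisfies $\|e\|_\infty\le\varepsilon_*$ on all the balls. When \eqref{car} holds, it also satisfies the hypothesis of Lemma \ref{lem:err}(ii).
\end{itemize}
For (P2) we used the first list, and the identity $g(U_j)=\delta\,g(w_j-w_i)$ on the curve $x=x_i(t)$.

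\subsection{The auxiliary clusters}
Let $\mathcal S$ be the set of primary states in their closed balls, together with the corresponding solutions of \eqref{car} in $\mathcal B_0$. It is weakly compact. At a point of $\mathcal S$, the auxiliary system on carrier $i$ with errors \eqref{eaux} has exactly one solution. So \emph{all copies of it emit the same pattern} $\mathfrak g$. By compactness and uniqueness, $\mathfrak g$ depends continuously on the point.

\begin{lemma}\label{lem:dense}
At each point of $\mathcal S$, the functions $\mathfrak g(\zeta\cdot Y)|_i$, $\zeta\in\R^2$, span a dense subspace of $C(\R/S\mathbb Z)$.
\end{lemma}

\begin{proof}
Let a measure annihilate these functions. Take $\zeta=\tau e_\vartheta$ and integrate against $\tau^{-2-i\omega}d\tau$ over $(1,\lambda)$. Put $\alpha=1+i\omega$. By (P1) we obtain a measure on the circle, equal to the given one up to a homeomorphism and a nonvanishing factor, whose convolution with $\mathfrak m_+(\cos\vartheta)_+^\alpha+\mathfrak m_-(\cos\vartheta)_-^\alpha$ is zero. The $j$-th Fourier coefficient of this kernel is
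\[
\big(\mathfrak m_++(-1)^j\mathfrak m_-\big)\,\frac{2^{-\alpha}\pi\,\Gamma(1+\alpha)}{\Gamma(1+\frac{\alpha+j}2)\,\Gamma(1+\frac{\alpha-j}2)} .
\]
It is nonzero by \eqref{mellin} and because $\alpha$ is not real. So the measure vanishes.
\end{proof}

By this lemma and a partition of unity on $\mathcal S$, we can give each primary cluster $A$ a finite set $\mathcal A(A)$ of auxiliary clusters $B$ on the same carrier, with vectors $\zeta_B$, such that
\begin{equation}\label{eprim}
e_k=\sum_{B\in\mathcal A(A)}q_k^B\,g_B(\zeta_B\cdot Y)\big|_i-h_k
\end{equation}
is below half the tolerance of $A$ whenever the carrier and auxiliary equations hold. The numbers $q_k^B$ are bounded, weakly continuous functions of the carrier and primary states on the whole balls.

The \emph{limit system} consists of \eqref{car} and the equations of all clusters, with the errors \eqref{eaux} and \eqref{eprim}. Let $\xi$ be its unknown and $\cF$ its fixed point map.

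\begin{proposition}\label{prop:limit}
The limit system has degree $\pm1$ on a bounded open subset $\cO$ of the product of the balls. On the weak closure of $\cO$, all errors are within their tolerances.
\end{proposition}

\begin{proof}
Let $\cO$ be the part of the open product where the carrier and auxiliary components of $\xi-\cF(\xi)$ have norm less than $\varepsilon_1$. By weak compactness, the errors \eqref{eprim} are within tolerance if $\varepsilon_1$ is small. Deform them linearly to zero. By Lemma \ref{lem:err}(i), no solution meets $\del\cO$. By excision we may then replace $\cO$ by the whole product. Now deform \eqref{eaux} to zero, and move the primary states that enter \eqref{car} to the centres of their balls. The result is a product of systems of degree $\pm1$.
\end{proof}

\section{Proof of Theorem \ref{thm:dss}}\label{sec:glue}

All choices made so far are fixed, and constants may depend on them. Let $\eta\in\lambda^{-\mathbb N}$ be small and put $\ell=\eta^{24}$.

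\subsection{The mixture}
The species are the carriers $U_i$, with mass $1$, and the members $V_{A,k}$ of all clusters. Let $n_A,D_A,\mu_A$ be the size and the constants of a cluster $A$. Put $K_A=\eta^{-8}$ if $A$ is primary and $K_A=\eta^{-7}$ if it is auxiliary. Its members have mass $K_AD_A\ell^2/n_A$. Let $T_A=\av{V_{A,k}}$. For primary $A$ and auxiliary $B$ put
\[
\hat T_A=T_A+\eta\sum_{B\in\mathcal A(A)}T_B,\qquad
Q_{A,k}=\eta^{-10}\sum_{B\in\mathcal A(A)}q_k^BT_B,\qquad
Q_{B,k}=\sum_{A\text{ primary}}q_k^AT_A .
\]
Since $\sum_j\theta_j=0$, the vector $Y$ is a linear function of the $U_j$. Define
\begin{align*}
\cQ={}&\eta^{-8}\sum_{A\text{ primary}}\hat T_A\Big(U_{i(A)}+\eta^9\sum_jU_j\Big)
+\sum_{i(A)<i(A')}\gamma_{AA'}\hat T_A\hat T_{A'}
+\eta^3\sum_{B\text{ auxiliary}}T_B\,\zeta_B\cdot Y\\
&+\sum_{\text{all }A}\frac{K_A}{\mu_A}\Big(\tfrac12T_A^2+\ell\av{V_{A,k}Q_{A,k}}\Big)
+\eta^5\Big(\sum_jU_j+\sum_{\text{all }A}T_A\Big)^2 .
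\end{align*}
The coefficients depend on $\xi$ but not on $(x,t)$. The terms with $Q$ are $O(\eta^6)$ and are dominated by the last term. The terms with $\zeta_B$ are dominated by the terms $\eta^2T_BU_j$ of the first sum. So all mixed second derivatives of $\cQ$ are positive.

The equation in \eqref{net} for a member of $A$ is
\begin{equation}\label{member}
\mu_AD_A\ell^2V_{k,xx}=\{V_k,\Phi_k\},\qquad \Phi_k=T_A+\mu_A\Psi_A+\ell Q_k .
\end{equation}
Here $\Psi_A$ is a linear form that does not depend on $k$. As linear forms,
\begin{equation}\label{Psi}
\Psi_A=U_{i(A)}+O(\eta^8),\qquad
\Psi_B=\Psi_A+\eta^{10}\zeta_B\cdot Y+O(\eta^{12})\quad\text{for }B\in\mathcal A(A).
\end{equation}

\subsection{Reconstruction of the potentials}
Let $\xi\in\bar\cO$. For each member we add an unknown $\varpi_k\in H^1(\R/S\mathbb Z)$, restricted to a large ball. Let $P_k$ be the $1$-homogeneous primitive of $r_k$ with $\int\chi\,P_k\,dy=\sqrt{-t_i}\,\varpi_k$. At each point $(x,t)$ with $t<0$ we determine the $V_k$ from
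\begin{equation}\label{rec}
V_k=\Phi_k-\mu\ell P_k(z_k,t_i),\qquad z_k=\Phi_k/\ell-\beta_k(t_i).
\end{equation}
Put $\tau=(T+\mu\Psi)/\ell$ and $\hat e_k=Q_k-\beta_k$, so that $z_k=\tau+\hat e_k$. The mean of \eqref{rec} over a cluster is
\begin{equation}\label{tau}
\av{P_k(\tau+\hat e_k,t_i)}=\Psi/\ell+\av{\beta_k+\hat e_k}/\mu .
\end{equation}

For the moment truncate $\hat e_k$ at the level $2\varepsilon\sqrt{-t_i}+\eta|\Psi|/\ell$, where $\varepsilon$ is the tolerance of the cluster. At any solution of \eqref{tau}, $|\tau|+\sqrt{-t}$ is comparable to $|\Psi|/\ell+\sqrt{-t}$. By Lemma \ref{lem:err}(i) and the H\"older continuity of the $r_k$, the $\tau$-derivative of the left side is then bounded below. That side tends to $\pm\infty$ with $\tau$. So there is a unique solution, and $\ell\tau$ is a Lipschitz function of $\Psi$ and the $\ell\hat e_k$.

These quantities in turn depend on $V$ with Lipschitz constant $O(\eta^8)$. The contraction principle solves the truncated problem, with $|V|\le C\varrho$. Comparing \eqref{tau} with \eqref{pattern} gives
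\begin{equation}\label{Tg}
T_A=g_A(\Psi_A)+o(1)|\Psi_A|+O(\eta^{12}\varrho)\qquad\text{as }\eta\to0 .
\end{equation}

The truncation is inactive. If $|\Psi|>\eta^{11}\varrho$, its level exceeds $\eta^{-12}\varrho$, while $\hat e_k=O(\eta^{-10}\varrho)$. If $|\Psi|\le\eta^{11}\varrho$, then $|x-x_i(t)|\le C\eta^8\varrho$. In that case \eqref{Psi}, \eqref{Tg} and the homogeneity of the patterns give
\begin{equation}\label{elim}
\hat e_k/\sqrt{-t_i}=e_k+o(1),
\end{equation}
with $e_k$ from \eqref{eaux} or \eqref{eprim}. Thus \eqref{rec} is solved. Differentiating it in $x$, we find
\begin{equation}\label{Phix}
V_{k,x}=(1-\mu r_k)\Phi_{k,x}>0,\qquad \Phi_{k,x}=\frac{U_{i,x}}{R_A}+O(\eta^8),\qquad R_A=\av{r_k(z_k,t_i)} .
\end{equation}
Here and below, the coefficients hidden in $O(\cdot)$ are smooth functions of $w_x$ and of the values $r_\alpha(z_\alpha)$ of all members $\alpha$, with bounds independent of $\eta$.

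\subsection{The reduced equations}
By \eqref{chain}, equation \eqref{member} is equivalent to two equations. The first is its derivative in $z_k$,
\begin{equation}\label{redr}
\cD r_k-(\del_sh_k-\tfrac12h_k)r_k'=-D\Big[(1-\mu r_k)\frac{\Phi_{k,x}}{U_{i,x}(x_i(t),t)}\Big]'' .
\end{equation}
The second is its integral against $\chi$. This has the form $\del_s\varpi_k-\frac12\varpi_k=\mathsf H_k$, where $\mathsf H_k$ is bounded independently of $\varpi$ and contains no derivatives of $r$ or $w_x$. As $\eta\to0$, $\mathsf H_k$ tends to a function of $\xi$ alone. Adding these limiting equations to the limit system does not change its degree.

Let $\Sigma=\sum_\alpha m_\alpha U_\alpha-Nx$, where the sum runs over all species. Add $U_{i,x}\del_*\Sigma$ to the right side of the equation of carrier $i$. Then add to it the equations of all members attached to that carrier. The brackets of size $\eta^{-8}$ and $\eta^{-7}$ cancel. There remains $\sum\gamma_{AA'}\{T_A,T_{A'}\}$, together with brackets with coefficients $O(\eta)$.

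We eliminate the time derivatives of the members by
\[
V_{k,t}=(1-\mu r_k)\Phi_{k,t}+\mu D\ell\,\del_z\big[(1-\mu r_k)\Phi_{k,x}\big],
\]
which is \eqref{member}. The result is
\begin{equation}\label{redw}
w_{i,xx}=\sum_{j\ne i}G^\eta_{ij}(U_{j,x}w_{i,t}-U_{i,x}w_{j,t})+U_{i,x}\del_*\sum_jw_j
+O(\eta)\big(w_t,w_{xx},\del_zr_\alpha,\varrho^{-2}V\big),
\end{equation}
where $G_{ij}^\eta=\sum\gamma_{AA'}(R_A^{-1}-\mu_A)(R_{A'}^{-1}-\mu_{A'})$ and the last term is linear in the listed arguments.

Suppose that \eqref{redr}, \eqref{redw} and the equations for $\varpi$ hold. Summing the equations of all species gives $\Sigma_{xx}=(\sum_iU_{i,x})\,\del_*\Sigma$. So $\Sigma=0$ by Lemma \ref{lem:A}(i), and \eqref{net} holds. It remains to solve the reduced equations, together with all the affine conditions.

\subsection{The frozen problem}
Freeze the coefficients, the maps $z_\alpha$ and the lower order terms. We keep as new unknowns $(\tilde w,\tilde r)$ the leading terms, including $\del_zr_\alpha$ in \eqref{redw}, and $r_\alpha''$ and $w_{xxx}$ in \eqref{redr}. On the strip $-\lambda^2\le t\le-1$,
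\begin{equation}\label{frames}
dz_\alpha\simeq dx/\ell,\qquad 1+|x|\le C(1+|z_\alpha|)\le C\ell^{-1}(1+|x|).
\end{equation}
Thus the norm of $\cL$ in the variable $z_\alpha$ is at most $C\ell^{-1/4}$ times that in $z_{\alpha'}$, and at most $C\ell^{-3/4}$ times that in $x$.

\emph{The carriers.} Let $\mathbf C=\diag(U_{i,x})$. Up to $O(\eta)$, the matrix in front of $w_t$ in \eqref{redw} is $\mathbf C$ times a symmetric, uniformly positive matrix. So a smooth approximation of $\mathbf C^{-1}$ serves as $\bE$ in Lemma \ref{lem:A}.

We check the oscillation in time. Away from the curves $x=x_i(t)$, the coefficients are uniformly close to the H\"older continuous coefficients of \eqref{car}. Near these curves $t\simeq-1$, and the bound on $\cD r$ gives $|P(z,t)-P(z,t')|\le C(1+|z|)^{1/4}|t-t'|^{1/2}$. So in a time $b^2$, $\ell z_\alpha$ changes by at most $C(b^{5/4}+\ell^{3/4}b)$. By Lemma \ref{lem:emb}, $\osc(b)\le Cb^{\gamma/4}+o(1)$ as $\eta\to0$.

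The fourth power of the $L^4$ norm of a $(-1)$-homogeneous $f$ is comparable to the integral of $\varrho|f|^4$ over the strip. Hence $\|\del_zr_\alpha\|_{L^4}\le C\ell^{1/4}\|r_\alpha\|_\cW$ in the variable $x$. The $x$-derivatives of the coefficients are therefore $O(\ell^{-3/4})$ in $L^4$.

Lemma \ref{lem:A}(ii) now bounds $\tilde w$ in $X$. Next differentiate the equation twice in $x$ and test with $W_L\bE\tilde w_{xx}$, as in \eqref{energy} with $z=x$. Difference quotients and a truncated weight justify this, and the terms with derivatives of $\bE$ are controlled by $\|\tilde w\|_X$. We obtain
\begin{equation}\label{west}
\|\tilde w\|_X+\ell^{3/4}\|\tilde w_x\|_\cW\le C(1+\eta\|\tilde r\|_\cW).
\end{equation}

\emph{The clusters.} Within a cluster, $dz_l/dz_k=1+O(\eta^8)$ and $|z_l-z_k|\le C+C\eta|z_k|$ on the strip. By \eqref{pos}, the leading part of \eqref{redr} that comes from $U_{i,x}/R_A$ satisfies the hypotheses of Lemma \ref{lem:B}, uniformly in $\eta$. By \eqref{frames}, the remaining terms are small in $\cL$:
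\begin{itemize}
\item the terms $O(\eta^8)\tilde r_\alpha''$ have norm $O(\eta^2)\|\tilde r\|_\cW$;
\item the terms $O(\ell^2)\tilde w_{xxx}$ have norm $O(\ell^{1/2})\,\ell^{3/4}\|\tilde w_x\|_\cW$;
\item the quadratic terms containing a factor $\eta^8$ or $\ell w_{xx}$ have norm $o(1)$.
\end{itemize}
With \eqref{west}, a Neumann series solves the frozen problem, with bounds independent of $\eta$. This defines a map $\cF_\eta$ on $\bar\cO$ whose fixed points solve the reduced equations. It takes values in the closed convex set $\mathcal K_\eta=\{\|w_x\|_\cW\le\ell^{-1}\}$. On $\bar\cO\cap\mathcal K_\eta$ the functions $w_{xx}$ are precompact in $L^4(W_1)$ by Lemma \ref{lem:emb}. So $\cF_\eta$ is continuous and compact there, by the argument of section \ref{sec:degree}.

\subsection{Conclusion}
Let $\eta\to0$ and $\xi_\eta\rightharpoonup\xi$ with $\xi_\eta\in\bar\cO$. By \eqref{tau}, $G^\eta_{ij}\to G_{ij}$ boundedly and almost everywhere. So the carrier components of $\cF_\eta(\xi_\eta)$ converge in $X$ to those of $\cF(\xi)$.

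In the variables of a cluster, $U_{i,x}/U_{i,x}(x_i(t),t)\to1$ locally uniformly. By \eqref{elim}, the maps $y_k\mapsto y_l$ converge locally uniformly to the translations in \eqref{err}. So the frozen operators converge strongly, and the quadratic terms converge in $\cL$ by Lemma \ref{lem:emb}. Hence $\cF_\eta(\xi_\eta)\to\cF(\xi)$. It follows that $\cF_\eta\to\cF$ uniformly on $\bar\cO$.

Approximate $\cF$ uniformly by a map $\cF'$ into a finite-dimensional space of smooth functions. For small $\eta$, the segment from $\cF'$ to $\cF_\eta$ takes values in $\mathcal K_\eta$ and has no fixed point on $\del\cO$. The fixed point index of $\cF_\eta$ relative to $\mathcal K_\eta$ (see \cite{GrDu03}) thus equals the degree in Proposition \ref{prop:limit}. So $\cF_\eta$ has a fixed point.

At this fixed point, $\cQ$ is a quadratic form with constant coefficients, and we have a $1$-homogeneous solution of \eqref{net}. The corresponding $\cc^*$ is positive by \eqref{Phix}, H\"older continuous on $\HH$, and satisfies $\cc^*_x\in L^4_{\rm loc}$. After eliminating $c_n$, system \eqref{MS} has the form
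\begin{equation}\label{quasi}
\cc_t=(\bA(\cc)\cc_x)_x ,
\end{equation}
with $\bA$ smooth and $\bE\bA$ positive definite, where $\bE$ is the Hessian of the entropy \cite{JuSt13}. Schauder theory shows that $\cc^*$ is smooth on $\HH$. Finally $c_1^*=(1+\delta w_{1,x})/N$. If $\mathcal B_0$ was chosen small, Proposition \ref{prop:car}(a) shows that $c_1^*(\cdot,0)$ is not constant on $(0,\infty)$. \qed

\section{Proof of Theorem \ref{thm:torus}}\label{sec:torus}

It suffices to treat $d=1$. Let $\mathbb L$ be the linearization of \eqref{quasi} at $\cc^*$. We first invert it in weighted spaces, following Kondrat'ev \cite{Ko67}.

For $\zeta\in\mathbb C$, let $\mathbb L$ act on $\zeta$-homogeneous functions of class $W^{2,1}_2$. After conjugation by $\varrho^{\zeta-1}$, Lemma \ref{lem:A}(i) shows that this is an analytic family of Fredholm operators of index zero. Let $v$ be in the kernel, with $\operatorname{Re}\zeta$ very negative. The energy $\mathcal E=\int\bar v\cdot\bE v\,dx$ satisfies $\mathcal E'\le C\mathcal E/|t|$. On the other hand it is multiplied by $\lambda^{-2\operatorname{Re}\zeta-1}$ in each period. So $v=0$.

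By the analytic Fredholm theorem, the family is invertible outside a discrete set, which is periodic in $\operatorname{Im}\zeta$. Choose a line $\operatorname{Re}\zeta=\nu\in(0,1)$ that avoids this set. Apply Plancherel's theorem to $\sum_j\lambda^{-j\zeta}v(\lambda^jx,\lambda^{2j}t)$. It shows that $\mathbb L$ is an isomorphism on $\HH$ for the norms
\[
\|v\|_\nu^2=\int\big(|v|^2+\varrho^2|v_x|^2+\varrho^4|v_{xx}|^2+\varrho^4|v_t|^2\big)\varrho^{-3-2\nu},\qquad
|f|_\nu^2=\int\varrho^{1-2\nu}|f|^2 .
\]
Sobolev's inequality on dyadic regions gives $|v|\le C\varrho^\nu\|v\|_\nu$.

Identify $\T$ with $(-\frac12,\frac12]$. Let $\cc^a=\chi(8x)\cc^*+(1-\chi(8x))\bar\cc$, where $\bar\cc$ is a positive constant state. The residual of $\cc^a$ in \eqref{quasi} is smooth and vanishes for $|x|\le\frac18$. On $\T\times(-T,0)$ its norm is therefore $O(T^{1/2})$.

The linearization $\mathbb L^a$ at $\cc^a$ has a right inverse there, bounded uniformly for small $T$. No initial value is prescribed. Given $f$, extended by zero, put $v_1=\chi(16x)\mathbb L^{-1}(\chi(16x)f)$. Then $f-\mathbb L^av_1$ vanishes for $|x|\le\frac1{16}$. Solve $\mathbb L^av_2=f-\mathbb L^av_1$ on $\{|x|>\frac1{64}\}$ with zero initial and boundary values. Then $\|v_2\|_{L^2H^1}\le CT^{1/2}|f|_\nu$. So $v_1+(1-\chi(32x))v_2$ solves $\mathbb L^av=f$ up to an error $CT^{1/2}|f|_\nu$, which a Neumann series removes.

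The nonlinear remainder is quadratic for these norms, because $W^{2,1}_2$ controls $v$ in $L^\infty$ and $v_x$ in $L^4$, and $\nu>0$. The contraction principle gives a solution $\cc=\cc^a+v$ with $|v|\le CT^{1/2}\varrho^\nu$. It is uniformly positive. By interior estimates on dyadic regions, it is smooth for $-T<t\le0$ except at the origin, and $|\cc_x|\le C/\varrho$ for $t\ge-T/2$.

Since $v\to0$ at the origin, $\cc(\cdot,0)$ has no limit as $x\downarrow0$. For the same reason, if $L$ is large, the oscillation of $\cc(\cdot,t)$ on $[L\sqrt{-t},\lambda L\sqrt{-t}]$ is bounded below as $t\uparrow0$. This gives the lower bound on the gradient. By \eqref{MS}, $|J|$ is comparable to $|\nabla\cc|$. Starting at $t=-T/2$ and shifting time completes the proof. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
Take the data of Theorem \ref{thm:torus}. Every weak solution satisfies the entropy equality \cite[Theorem 2]{BGT25}. A weak solution satisfying the entropy inequality coincides with a smooth positive solution with the same data \cite[Theorem 1]{HuJuTz22}. That theorem is stated for no-flux conditions, and its proof applies unchanged on the torus. So every weak solution equals $\cc$ for $t<T$. It has unbounded fluxes, and it is discontinuous at $\{x_1=0,\ t=T\}$.
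\end{proof}

\section{Discussion}\label{sec:disc}

The oscillation of $\cc^*$ in $\ln(-t)$ cannot be removed. Suppose that $\cc=\cc(y)$ and $J=j(y)/\sqrt{-t}$ solve \eqref{MS}, with $y=x/\sqrt{-t}$. Then
\[
j_i'=\frac y2\sum_{k\ne i}\frac{c_kj_i-c_ij_k}{D_{ik}} .
\]
Multiply by $\sgn j_i$ and sum over $i$. For $y>0$ this gives $|j|_1'\ge y|j|_1/(2\max D_{ik})$. So a profile with bounded derivative has $j=0$ and is constant.

The number of species in our example is very large, as is the ratio of the largest to the smallest $D_{ij}$, and we have estimated neither. By \cite{Bo26b}, at least four species are needed. The coefficients come from a fixed point argument, and we do not claim that the singularity persists under arbitrary perturbations of them.

Finally, Corollary \ref{cor} shows that the uniqueness class of \cite{GKT} can be empty for smooth positive data. Weak solutions continue past the singular time \cite{JuSt13}. We do not decide whether that continuation is unique.

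\end{document}
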